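\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Quotient equations with mixed order]{Classification of solutions to conformally invariant quotient equations with mixed order and sharp inequalities between total $Q$-curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_{\tau}$ denote the $Q$-curvature of order $2\tau$, and let $0<s\leq1$ and $2s\leq\sigma\leq\frac n2$. We prove that every conformal metric on $\mathbb{S}^{n}$ satisfying
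\[
Q_{\sigma}=\kappa\,Q_{s},\qquad Q_{s}\geq0,
\]
with a constant $\kappa>0$, is round. The critical order $2\sigma=n$, in which the nonlinearity is exponential, is included. From this we derive a two-parameter family of sharp inequalities between the total curvatures of orders $2s$ and $2\sigma$ for metrics with $Q_{s}\geq0$. For $s=1$ we remove the sign condition. In particular, in every dimension $n\geq4$, Beckner's inequality remains true when the volume is replaced by the total scalar curvature. Such results were previously known for the pair $(\sigma,s)=(2,1)$. The proof uses the method of moving spheres with a signed mass defect, together with a reflection identity that makes the nonlocal nonlinearity cooperative.
\end{abstract}
\maketitle

{\small\noindent{\bf Keywords:} Classification of solutions; Mixed order; $Q$-curvature; Method of moving spheres; Sharp Sobolev inequalities; Beckner's inequality.

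\noindent{\bf 2020 MSC} Primary: 35B53; Secondary: 35R11, 46E35, 53C18.}

\section{Introduction}

\subsection{Quotient equations with critical order and exponential nonlinearity}
The main object of this paper is the following equation of mixed order on the unit sphere $(\Sn,g_{0})$, $n\geq1$:
\begin{equation}\label{PDE}
P_{\frac n2}\varphi+t\,(n-1)!=\kappa\,e^{\beta\varphi}P_{s}\big(e^{\beta\varphi}\big),\qquad \beta:=\frac n2-s,
\end{equation}
where $0<s\leq\min\{1,\frac n4\}$, $\kappa>0$ and $0<t\leq1$. Solutions are understood to be smooth.

For $0<\tau\leq\frac n2$, $P_{\tau}$ is the conformally covariant operator of order $2\tau$ that multiplies spherical harmonics of degree $k$ by $\Gamma(k+\frac n2+\tau)/\Gamma(k+\frac n2-\tau)$ (see \cite{Be,Br,CG}). The $Q$-curvatures of $g=e^{2\varphi}g_{0}$ are
\[
Q_{\tau}=\frac{2}{n-2\tau}\,e^{-(\frac n2+\tau)\varphi}P_{\tau}\big(e^{(\frac n2-\tau)\varphi}\big)\quad\Big(\tau<\frac n2\Big),\qquad
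Q_{\frac n2}=e^{-n\varphi}\big(P_{\frac n2}\varphi+(n-1)!\big).
\]
Up to constant factors, $Q_{1}$ is the scalar curvature and $Q_{2}$ is the fourth order curvature of Paneitz and Branson. We write $\mathrm{d}\xi$ for the uniform probability measure on $\Sn$. We call $g$ \emph{round} if it is a constant multiple of $\Phi^{*}g_{0}$ for a M\"obius transformation $\Phi$.

For $t=1$, equation \eqref{PDE} says that the quotient $Q_{n/2}/Q_{s}$ is constant. When $n=2$ and $s=\frac12$, stereographic projection turns it into
\begin{equation}\label{planar}
-\Delta v=\kappa\,e^{\frac v2}(-\Delta)^{\frac12}e^{\frac v2}\qquad\text{in }\R^{2}.
\end{equation}

Metrics for which a single $Q_{\tau}$ is constant have been classified by Chen and Li \cite{CL}, Chang and Yang \cite{CY}, Lin \cite{Lin}, Wei and Xu \cite{WX}, Chen, Li and Ou \cite{CLO} and Li \cite{Li}, among others. The corresponding sharp inequalities compare a total curvature with the volume. For $0\leq\tau<\frac n2$ put
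\[
\cE_{\tau}(g):=\left(\frac{\int Q_{\tau}(g)\dd V_{g}}{\int Q_{\tau}(g_{0})\dd V_{g_{0}}}\right)^{\frac{1}{n-2\tau}},
\]
where $Q_{0}:=1$. The limit as $\tau\to\frac n2$ is
\[
\cE_{\frac n2}(g):=\exp\left(\int_{\Sn}\varphi\dd\xi+\frac{1}{2(n-1)!}\int_{\Sn}\varphi P_{\frac n2}\varphi\dd\xi\right).
\]
These quantities are M\"obius invariant and scale like a length. The sharp Sobolev inequalities of Lieb \cite{Lieb}, and their endpoint form due to Onofri \cite{On}, Carlen and Loss \cite{CLo} and Beckner \cite{Be}, state that
\begin{equation}\label{Beckner}
\cE_{0}(g)\leq\cE_{\tau}(g),\qquad 0<\tau\leq\frac n2.
\end{equation}

It is natural to ask whether two total curvatures can be compared with each other. Is $\cE_{s}\leq\cE_{\sigma}$ for $0<s<\sigma$, and are the critical points of $\cE_{\sigma}/\cE_{s}$ round? For the $\sigma_{k}$-curvatures, which all have order two, inequalities of this type were proved by Guan and Wang \cite{GW}. The study of curvatures of different orders is recent. Ge, Wang and Wei \cite{GWW} introduced the Yamabe problem for $Q_{2}/Q_{1}$ and proved the sharp inequality for metrics of positive scalar curvature on the sphere. Frank, Ge, Wang and Wei \cite{FGWW} obtained a sharp inequality between the same two curvatures on $\R^{n}$. Lu \cite{Lu} proved a Liouville theorem for entire solutions of the constant $Q_{2}/Q_{1}$ equation, by rewriting it as a cooperative system for $u$ and $-\Delta u-Ku^{q}$. These works concern $(\sigma,s)=(2,1)$, and we claim nothing new for that pair. To our knowledge, both questions were open for the other pairs treated below.

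Our result in the critical order is the following.

\begin{thm}\label{thm0}
Let $n\geq1$ and $0<s\leq\min\{1,\frac n4\}$. Let $g=e^{2\varphi}g_{0}$ be a smooth metric with $Q_{s}\geq0$.

\emph{(i)} Suppose that $\varphi$ solves \eqref{PDE}. If $t=1$, then $g$ is round. If $0<t<1$, then $\varphi$ is constant.

\emph{(ii)} We have $\cE_{s}(g)\leq\cE_{\frac n2}(g)$, that is,
\begin{equation}\label{ineq0}
\frac{1}{n-2s}\ln\frac{\int_{\Sn}e^{\beta\varphi}P_{s}(e^{\beta\varphi})\dd\xi}{P_{s}(1)}\leq\int_{\Sn}\varphi\dd\xi+\frac{1}{2(n-1)!}\int_{\Sn}\varphi P_{\frac n2}\varphi\dd\xi .
\end{equation}
Equality holds if and only if $g$ is round.
\end{thm}

\begin{rem}
By \eqref{Beckner}, the left side of \eqref{ineq0} is at least $\frac1n\ln\int e^{n\varphi}\dd\xi$. Thus \eqref{ineq0} refines Beckner's inequality for these metrics. The hypothesis $Q_{s}\geq0$ holds whenever $Q_{n/2}\geq0$ (Lemma \ref{pos}). On $\mathbb{S}^{2}$ with $s=\frac12$ we obtain, for metrics with $Q_{1/2}\geq0$, the following form of Onofri's inequality:
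\[
\ln\left(2\int_{\mathbb{S}^{2}}e^{\frac\varphi2}\Big(-\Delta+\frac14\Big)^{\frac12}e^{\frac\varphi2}\dd\xi\right)\leq\int_{\mathbb{S}^{2}}\varphi\dd\xi+\frac12\int_{\mathbb{S}^{2}}|\nabla\varphi|^{2}\dd\xi .
\]
\end{rem}

Let us describe the ideas of the proof.

The starting point is the work of Dai and Qin \cite{DQ} on the planar system $(-\Delta)^{\frac12}u=e^{pv}$, $-\Delta v=u^{4}$, which contains the same two operators as \eqref{planar}. They compare a solution with its inversions through a cooperative system of integral equations of different orders. In the equation of critical order, any deviation of the total mass from its conformal value leaves an extra term of one sign, and this term prevents the spheres from stopping. We use the same mechanism. In \eqref{PDE} the mass defect is $(1-t)(n-1)!$. It makes the variational problem behind \eqref{ineq0} compact, and it forces the maximizers to be constant.

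The new difficulty is that the operator of lower order appears inside the nonlinearity, so the equation is not cooperative as it stands. Let $h$ be the difference between a solution and its reflection. We write the difference of the two right-hand sides as
\[
\kappa A(-\Delta)^{s}(Ah)+Mh,
\]
where $A$ is a secant slope of the exponential function. Both $A$ and $M$ are even under the reflection, and $M>0$ because $Q_{s}>0$. The localization formula for $(-\Delta)^{s}$ (see \cite{FLS,LY}) then shows that this expression is cooperative in the pair $(h,(-\Delta)^{s}h)$; see Lemma \ref{key}. This replaces the local rewriting in \cite{Lu}, which relies on the chain rule.

\subsection{Quotient equations with subcritical order}
For $0<s\leq1$ and $2s\leq\sigma<\frac n2$, the equation $Q_{\sigma}/Q_{s}=\mathrm{const}$ for the metric $u^{\frac{4}{n-2\sigma}}|\mathrm{d}x|^{2}$ reads
\begin{equation}\label{PDE1}
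(-\Delta)^{\sigma}u=\kappa\,u^{\theta-1}(-\Delta)^{s}\big(u^{\theta}\big)\quad\text{in }\R^{n},\qquad\theta:=\frac{n-2s}{n-2\sigma}>1,
\end{equation}
with $\kappa>0$. Every smooth conformal metric on $\Sn$ corresponds to a function $u$ in $C^{\infty}(\R^{n})\cap\dot H^{\sigma}(\R^{n})$.

\begin{thm}\label{thm1}
Let $0<s\leq1$ and $2s\leq\sigma<\frac n2$.

\emph{(i)} If $u\in C^{\infty}(\R^{n})\cap\dot H^{\sigma}(\R^{n})$ is a positive solution of \eqref{PDE1} with $(-\Delta)^{s}(u^{\theta})\geq0$, then
\begin{equation}\label{bubble}
u(x)=c\left(\frac{2a}{1+a^{2}|x-x_{0}|^{2}}\right)^{\frac{n-2\sigma}{2}}
\end{equation}
for some $a>0$ and $x_{0}\in\R^{n}$, where $c>0$ and $c^{2\theta-2}=P_{\sigma}(1)/(\kappa P_{s}(1))$.

\emph{(ii)} Every smooth conformal metric $g$ on $\Sn$ with $Q_{s}\geq0$ satisfies $\cE_{s}(g)\leq\cE_{\sigma}(g)$. Equality holds if and only if $g$ is round.
\end{thm}

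\subsection{Extensions to metrics with sign-changing scalar curvature}
When the lower order curvature is the scalar curvature, the inequalities hold without any sign condition.

\begin{thm}\label{thm2}
Let $n\geq4$.

\emph{(i)} Let $2\leq\sigma<\frac n2$ and $\theta=\frac{n-2}{n-2\sigma}$. For all $u\in\dot H^{\sigma}(\R^{n})$,
\begin{equation}\label{ineq1}
\frac{4}{n(n-2)|\Sn|}\int_{\R^{n}}\big|\nabla|u|^{\theta}\big|^{2}\dd x\leq\left(\frac{1}{P_{\sigma}(1)|\Sn|}\int_{\R^{n}}\big|(-\Delta)^{\frac\sigma2}u\big|^{2}\dd x\right)^{\theta}.
\end{equation}
Equality holds exactly for the functions \eqref{bubble} with $c\in\R$.

\emph{(ii)} For all $\varphi\in H^{\frac n2}(\Sn)$,
\begin{equation}\label{ineq2}
\begin{split}
&\frac{1}{n-2}\ln\int_{\Sn}e^{(n-2)\varphi}\Big(1+\frac{n-2}{n}|\nabla\varphi|^{2}\Big)\dd\xi\\
&\qquad\leq\int_{\Sn}\varphi\dd\xi+\frac{1}{2(n-1)!}\int_{\Sn}\varphi P_{\frac n2}\varphi\dd\xi .
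\end{split}
\end{equation}
Equality holds if and only if $e^{2\varphi}g_{0}$ is round.
\end{thm}

\begin{rem}
The integral on the left of \eqref{ineq2} is the normalized total scalar curvature of $e^{2\varphi}g_{0}$. Our method does not cover $s>1$ or $s<\sigma<2s$. We do not know whether the sign condition can be dropped from the inequalities when $s<1$, and we do not treat entire solutions of infinite energy.
\end{rem}

Sections 2, 3 and 4 contain the proofs of Theorems \ref{thm0}, \ref{thm1} and \ref{thm2}, respectively. The letters $c$ and $C$ stand for positive constants that need not be the same at each occurrence.

\section{Proof of Theorem \ref{thm0}}

In this section $0<s\leq1$, $2s\leq\sigma\leq\frac n2$, and
\[
\gamma:=\frac n2-\sigma\geq0,\qquad\beta:=\frac n2-s>\gamma .
\]
Theorem \ref{thm0} concerns $\gamma=0$. We carry out the classification for all $\gamma\geq0$, since it is needed again in Section 3.

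We first recall some standard facts (see \cite{Be,Br,JLX}). Given $\zeta\in\Sn$, the \emph{chart $\zeta$} is the stereographic projection that sends $\zeta$ to $\infty$ and $-\zeta$ to $0$. We use it to identify functions on $\Sn$ with functions on $\R^{n}$. In this chart $g_{0}=\rho^{2}|\mathrm{d}x|^{2}$, where $\rho=\frac{2}{1+|x|^{2}}=\frac12|\xi-\zeta|^{2}$, and
\begin{equation}\label{cov}
\begin{gathered}
(-\Delta)^{\tau}(\rho^{\frac n2-\tau}f)=\rho^{\frac n2+\tau}P_{\tau}f,\qquad(-\Delta)^{\frac n2}\ln\rho=(n-1)!\,\rho^{n},\\
\int_{\R^{n}}\big|(-\Delta)^{\frac\tau2}(\rho^{\frac n2-\tau}f)\big|^{2}\dd x=|\Sn|\int_{\Sn}fP_{\tau}f\dd\xi .
\end{gathered}
\end{equation}
For $\tau<\frac n2$, the kernel of $P_{\tau}^{-1}$ is $c|\xi-\eta|^{2\tau-n}$. The Green function of $P_{n/2}$ is $-c\ln|\xi-\eta|$. The operator $L_{s}:=P_{s}-P_{s}(1)$ equals $-\Delta$ if $s=1$, and
\[
L_{s}f(\xi)=c\,\mathrm{P.V.}\!\int_{\Sn}\frac{f(\xi)-f(\eta)}{|\xi-\eta|^{n+2s}}\dd\eta\qquad\text{if }s<1.
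\]
In particular, for smooth $f$ and smooth convex $F$,
\begin{equation}\label{convex}
L_{s}F(f)\leq F'(f)L_{s}f .
\end{equation}
We write $G_{\tau}:=(-\Delta)^{-\tau}$ for the Riesz potential on $\R^{n}$, $0<\tau<\frac n2$, and $G_{0}:=\mathrm{Id}$.

Let $g=e^{2\varphi}g_{0}$ be smooth. In a chart we put $v:=\varphi+\ln\rho$ and
\[
U:=\begin{cases}e^{\gamma v}/\gamma&\text{if }\gamma>0,\\ v&\text{if }\gamma=0,\end{cases}\qquad W:=\frac{e^{\beta v}}{\beta},\qquad V:=e^{(\beta-\gamma)v}.
\]
Then $W=F(U)$ for a fixed smooth function $F$, with
\[
F'(U)=V,\qquad F''(U)=(\beta-\gamma)e^{(\beta-2\gamma)v}>0 .
\]
By \eqref{cov},
\[
\mu:=(-\Delta)^{\sigma}U=Q_{\sigma}e^{(n-\gamma)v},\qquad\nu:=(-\Delta)^{s}W=Q_{s}e^{(n-\beta)v}.
\]
The function $U$ is the Riesz potential of $\mu$ if $\gamma>0$. If $\gamma=0$, it is the logarithmic potential of $\mu$ up to a constant. In both cases
\begin{equation}\label{rep}
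(-\Delta)^{\tau}U=G_{\sigma-\tau}\mu\qquad\text{for }0<\tau<\sigma .
\end{equation}

We begin with a positivity lemma. Results of this kind for other pairs of curvatures appear in \cite{GM,LX}.

\begin{lem}\label{pos}
If $g$ is smooth and $Q_{\sigma}\geq0$ on $\Sn$, then $Q_{s}>0$ on $\Sn$.
\end{lem}
\begin{proof}
Note that $Q_{\sigma}\not\equiv0$, because its integral is positive. Fix $\xi_{0}\in\Sn$.

Let $s=1$. The gradient at $\xi_{0}$ of $\ln|\xi-\zeta|^{2}$ points away from $\zeta$ and has length $\cot(d/2)$, where $d$ is the geodesic distance from $\xi_{0}$ to $\zeta$. Hence
\begin{equation}\label{pole}
\big\{\nabla\ln|\cdot-\zeta|^{2}(\xi_{0}):\ \zeta\neq\xi_{0}\big\}=T_{\xi_{0}}\Sn .
\end{equation}
We may therefore choose a chart in which $\nabla U=0$ at $\xi_{0}$. At that point $\nu=V(-\Delta U)=V\,G_{\sigma-1}\mu>0$.

Let $s<1$. There is a nonzero measure $m$ with smooth nonnegative density such that
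\[
e^{\gamma\varphi(\xi)}=\int|\xi-\eta|^{-2\gamma}\dd m(\eta)\qquad\text{if }\gamma>0.
\]
If $\gamma=0$, we have instead $\varphi(\xi)=\mathrm{const}-2\int\ln|\xi-\eta|\dd m(\eta)$, and $m$ is a probability measure. Let $m_{0}$ be the probability measure proportional to $|\xi_{0}-\eta|^{-2\gamma}\dd m(\eta)$, and let $k(\xi,\eta):=|\xi_{0}-\eta|^{2}/|\xi-\eta|^{2}$. Then $e^{\varphi(\xi)-\varphi(\xi_{0})}$ is the $L^{\gamma}(m_{0})$ mean of $k(\xi,\cdot)$, read as the geometric mean when $\gamma=0$. Since $\beta>\gamma$, Jensen's inequality gives
\[
w(\xi):=e^{\beta(\varphi(\xi)-\varphi(\xi_{0}))}\leq Y(\xi):=\int k(\xi,\eta)^{\beta}\dd m_{0}(\eta).
\]
There is equality at $\xi_{0}$. For $\xi\neq\xi_{0}$ the inequality is strict, since $k(\xi,\cdot)$ is not constant on any open set.

The function $P_{s}Y$ is a smooth multiple of $|\xi_{0}-\xi|^{2(\beta-\gamma)}$. It is therefore H\"older continuous and vanishes at $\xi_{0}$. In particular $Y\in C^{2s+\epsilon}$ for some $\epsilon>0$, and the integral formula for $L_{s}$ gives $P_{s}(Y-w)(\xi_{0})<0$. Thus $P_{s}w(\xi_{0})>0$.
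\end{proof}

We now set up the method of moving spheres. Fix a chart $\zeta$ and a unit vector $e\in\R^{n}$. For $\lambda\geq0$ let
\[
\Sigma_{\lambda}:=\{x\cdot e<\lambda\},\qquad x^{\lambda}:=x+2(\lambda-x\cdot e)e,\qquad f^{\lambda}(x):=f(x^{\lambda}).
\]
On $\Sn$, the map $x\mapsto x^{\lambda}$ is the inversion in a sphere through $\zeta$. This sphere shrinks to $\zeta$ as $\lambda\to\infty$, and it is a great sphere only for $\lambda=0$. We call $f$ \emph{even} if $f^{\lambda}=f$ and \emph{odd} if $f^{\lambda}=-f$. If $f$ is odd and $\tau>0$, then
\begin{equation}\label{odd}
G_{\tau}f(x)=c\int_{\Sigma_{\lambda}}\left(|x-y|^{2\tau-n}-|x-y^{\lambda}|^{2\tau-n}\right)f(y)\dd y ,
\end{equation}
and this kernel is positive for $x,y\in\Sigma_{\lambda}$.

Let $X_{\lambda}$ be the space of odd functions $\psi$ such that $\hat\psi:=\rho^{-\gamma}\psi\in H^{\sigma}(\Sn)$, with
\[
[\psi,\chi]:=\int_{\R^{n}}(-\Delta)^{\frac\sigma2}\psi\,(-\Delta)^{\frac\sigma2}\chi\dd x,\qquad[\psi]^{2}:=[\psi,\psi].
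\]
For $\lambda$ in a bounded set we have
\begin{equation}\label{equiv}
\|\hat\psi\|_{H^{\sigma}(\Sn)}\leq C[\psi],\qquad\psi\in X_{\lambda}.
\end{equation}
For $\gamma>0$ this follows from \eqref{cov}. For $\gamma=0$, let $\bar\psi$ be the mean of $\psi$ on $\Sn$. Then $\|\psi-\bar\psi\|_{H^{\sigma}}\leq C[\psi]$. The identity $(\psi-\bar\psi)+(\psi-\bar\psi)^{\lambda}=-2\bar\psi$ bounds $\bar\psi$ as well.

Thus $(-\Delta)^{\sigma/2}$ is an isometry from $X_{\lambda}$ onto the odd functions in $L^{2}(\R^{n})$, and its inverse is given by \eqref{odd}. We introduce the cone
\[
\cC_{\lambda}:=\big\{\psi\in X_{\lambda}:\ (-\Delta)^{\frac\sigma2}\psi\geq0\text{ in }\Sigma_{\lambda}\big\}.
\]
By \eqref{odd}, every nonzero element of $\cC_{\lambda}$ is positive in $\Sigma_{\lambda}$.

Assume that $Q_{s}>0$ and $\kappa>0$. Put $h_{\lambda}:=U-U^{\lambda}$ and
\begin{align*}
A&:=\int_{0}^{1}F'(U^{\lambda}+\tau h_{\lambda})\dd\tau,\\
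M&:=\kappa\int_{0}^{1}\big(\tau\nu+(1-\tau)\nu^{\lambda}\big)F''(U^{\lambda}+\tau h_{\lambda})\dd\tau .
\end{align*}
Both $A$ and $M$ are even and positive. The function $\ln(\rho^{\lambda}/\rho)$ is the logarithm of the conformal factor of the inversion, so it is smooth on $\Sn$. Hence so are $v-\ln\rho$ and $v^{\lambda}-\ln\rho$. It follows that
\begin{equation}\label{smooth}
\rho^{-\gamma}h_{\lambda},\qquad\rho^{\gamma-\beta}A,\qquad\rho^{-2\sigma}M\qquad\text{are smooth on }\Sn,
\end{equation}
with bounds that are uniform for bounded $\lambda$. In particular $h_{\lambda}\in X_{\lambda}$. For $\psi,\chi\in X_{\lambda}$ we define
\[
B_{\lambda}(\psi,\chi):=\kappa\int_{\R^{n}}(-\Delta)^{\frac s2}(A\psi)\,(-\Delta)^{\frac s2}(A\chi)\dd x+\int_{\R^{n}}M\psi\chi\dd x .
\]

The following lemma is the main step.

\begin{lem}\label{key}
Assume that $Q_{s}>0$, and let $\psi,\chi\in X_{\lambda}$.

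\emph{(i)} We have $\kappa\int_{\R^{n}}(V\nu-V^{\lambda}\nu^{\lambda})\psi\dd x=B_{\lambda}(h_{\lambda},\psi)$.

\emph{(ii)} We have $|B_{\lambda}(\psi,\chi)|\leq C\|\hat\psi\|_{H^{s}(\Sn)}\|\hat\chi\|_{H^{s}(\Sn)}$, uniformly for bounded $\lambda$.

\emph{(iii)} If $\psi,\chi\in\cC_{\lambda}$ are nonzero, then $B_{\lambda}(\psi,\chi)>0$.
\end{lem}
\begin{proof}
(i) By the fundamental theorem of calculus, $W-W^{\lambda}=Ah_{\lambda}$ and
\begin{align*}
V-A&=h_{\lambda}\int_{0}^{1}\tau F''(U^{\lambda}+\tau h_{\lambda})\dd\tau,\\
A-V^{\lambda}&=h_{\lambda}\int_{0}^{1}(1-\tau)F''(U^{\lambda}+\tau h_{\lambda})\dd\tau .
\end{align*}
Consequently,
\begin{align*}
\kappa(V\nu-V^{\lambda}\nu^{\lambda})&=\kappa A(\nu-\nu^{\lambda})+\kappa(V-A)\nu+\kappa(A-V^{\lambda})\nu^{\lambda}\\
&=\kappa A(-\Delta)^{s}(Ah_{\lambda})+Mh_{\lambda}.
\end{align*}
Multiply by $\psi$ and integrate. By \eqref{cov} and \eqref{smooth}, the integration by parts takes place on $\Sn$.

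(ii) This follows from \eqref{cov} and \eqref{smooth}, since
\[
\rho^{-\beta}A\psi=(\rho^{\gamma-\beta}A)\hat\psi,\qquad M\psi\chi=\rho^{n}(\rho^{-2\sigma}M)\hat\psi\hat\chi .
\]

(iii) We have $\int M\psi\chi\dd x>0$. It remains to show that
\[
I:=\int_{\R^{n}}(-\Delta)^{\frac s2}(A\psi)\,(-\Delta)^{\frac s2}(A\chi)\dd x\geq0.
\]
By the bound just proved and by density, we may assume that $\psi=G_{\sigma/2}f_{1}$ and $\chi=G_{\sigma/2}f_{2}$, where $f_{1},f_{2}\in C_{c}^{\infty}(\R^{n})$ are odd and nonnegative in $\Sigma_{\lambda}$. The $f_{i}$ have mean zero and $\sigma\leq\frac n2$, so $\psi$ and $\chi$ belong to $H^{k}(\R^{n})$ for every $k$. The function $A$ and its derivatives are bounded.

With subscripts denoting evaluation, we have the algebraic identity
\begin{align*}
&2(A_{x}\psi_{x}-A_{y}\psi_{y})(A_{x}\chi_{x}-A_{y}\chi_{y})\\
&\quad=(A_{x}^{2}\psi_{x}-A_{y}^{2}\psi_{y})(\chi_{x}-\chi_{y})+(A_{x}^{2}\chi_{x}-A_{y}^{2}\chi_{y})(\psi_{x}-\psi_{y})\\
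&\qquad+(A_{x}-A_{y})^{2}(\psi_{x}\chi_{y}+\psi_{y}\chi_{x}).
\end{align*}
For $s<1$ we integrate it against $|x-y|^{-n-2s}$ and obtain
\[
I=\frac12\int_{\R^{n}}A^{2}\big(\psi(-\Delta)^{s}\chi+\chi(-\Delta)^{s}\psi\big)\dd x+I',
\]
where
\[
I'=c\iint_{\R^{n}\times\R^{n}}\frac{(A_{x}-A_{y})^{2}}{|x-y|^{n+2s}}\,\psi_{x}\chi_{y}\dd x\dd y .
\]
For $s=1$ the product rule gives the same formula with $I'=\int|\nabla A|^{2}\psi\chi\dd x\geq0$.

Since $\sigma\geq2s$, the functions $(-\Delta)^{s}\psi=G_{\frac\sigma2-s}f_{1}$ and $(-\Delta)^{s}\chi=G_{\frac\sigma2-s}f_{2}$ are odd and nonnegative in $\Sigma_{\lambda}$. The first term in $I$ is therefore nonnegative. For $s<1$, the evenness of $A$ gives
\[
I'=2c\iint_{\Sigma_{\lambda}\times\Sigma_{\lambda}}(A_{x}-A_{y})^{2}\left(\frac{1}{|x-y|^{n+2s}}-\frac{1}{|x-y^{\lambda}|^{n+2s}}\right)\psi_{x}\chi_{y}\dd x\dd y,
\]
which is also nonnegative. This proves the lemma.
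\end{proof}

We can now classify the solutions.

\begin{prop}\label{class}
Let $g=e^{2\varphi}g_{0}$ be smooth, with $Q_{s}\geq0$ and
\begin{equation}\label{eqD}
Q_{\sigma}=\kappa Q_{s}+De^{-n\varphi}.
\end{equation}
Here $\kappa>0$ and $D\geq0$ are constants, and $D=0$ if $\gamma>0$. If $D=0$, then $g$ is round. If $D>0$, then $\varphi$ is constant.
\end{prop}
\begin{proof}
By \eqref{eqD} we have $Q_{\sigma}\geq0$. Lemma \ref{pos} gives $Q_{s}>0$, and then $Q_{\sigma}>0$. If $D=0$, the equation is M\"obius invariant, so by Hersch's lemma \cite{H} we may assume that
\begin{equation}\label{bal}
\int_{\Sn}\xi\,e^{n\varphi}\dd\xi=0 .
\end{equation}
We shall prove that $\varphi$ is constant in both cases.

Fix $\zeta$ and $e$. In the chart, \eqref{eqD} reads $\mu=\kappa V\nu+D\rho^{n}$. By Lemma \ref{key}(i),
\begin{equation}\label{weak}
[h_{\lambda},\psi]=B_{\lambda}(h_{\lambda},\psi)+2D\int_{\Sigma_{\lambda}}\big(\rho^{n}-(\rho^{\lambda})^{n}\big)\psi\dd x,\qquad\psi\in X_{\lambda}.
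\end{equation}
The last term comes from the mass defect. For $\lambda>0$ we have $\rho>\rho^{\lambda}$ in $\Sigma_{\lambda}$, so this term is nonnegative when $\psi\in\cC_{\lambda}$. By \eqref{rep}, the function
\[
f_{\lambda}:=(-\Delta)^{\frac\sigma2}h_{\lambda}=G_{\frac\sigma2}\mu-(G_{\frac\sigma2}\mu)^{\lambda}=G_{\frac\sigma2}(\mu-\mu^{\lambda})
\]
is continuous in $(\lambda,x)$.

\medskip
\emph{Step 1. Starting the spheres near $\zeta$.} We show that $h_{\lambda}\in\cC_{\lambda}$ for all large $\lambda$. By \eqref{odd}, it suffices to prove that $\mu\geq\mu^{\lambda}$ in $\Sigma_{\lambda}$.

Since $Q_{\sigma}>0$, we have $\ln\mu=(n-\gamma)\ln\rho+\ell$, with $\ell$ smooth on $\Sn$. For $x\in\Sigma_{\lambda}$ put $q:=\rho(x)/\rho(x^{\lambda})>1$. We have $\rho(x^{\lambda})^{-1}-\rho(x)^{-1}=\lambda|x-x^{\lambda}|$. Hence the chordal distance between the points $x$ and $x^{\lambda}$ on $\Sn$ is
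\[
|x-x^{\lambda}|\big(\rho(x)\rho(x^{\lambda})\big)^{\frac12}=\lambda^{-1}\big(q^{\frac12}-q^{-\frac12}\big).
\]
It follows that
\[
\ln\frac{\mu(x)}{\mu(x^{\lambda})}\geq(n-\gamma)\ln q-C\min\Big\{1,\ \lambda^{-1}\big(q^{\frac12}-q^{-\frac12}\big)\Big\}.
\]
The right side is positive when $q$ exceeds some $q_{0}$ independent of $\lambda$. For $1<q\leq q_{0}$ we have $q^{1/2}-q^{-1/2}\leq C\ln q$, so it is again positive once $\lambda$ is large.

\medskip
\emph{Step 2. Moving the spheres up to a great sphere.} Define
\[
\lambda_{0}:=\inf\big\{\lambda\geq0:\ h_{\lambda'}\in\cC_{\lambda'}\text{ for all }\lambda'\geq\lambda\big\}.
\]
By continuity, $h_{\lambda_{0}}\in\cC_{\lambda_{0}}$. We claim that $\lambda_{0}=0$. Suppose that $\lambda_{0}>0$.

First, we cannot have both $D=0$ and $h_{\lambda_{0}}\equiv0$. In that case the measure $e^{n\varphi}\dd\xi$ would be invariant under the inversion $\Phi$ in a sphere that is not a great sphere. Let $\omega$ be the center of the smaller cap bounded by this sphere. In the chart $-\omega$, the map $\Phi$ sends a point of modulus $r$ to one of modulus $r'=r_{0}^{2}/r$, where $r_{0}<1$. Therefore, for $\xi\neq\pm\omega$,
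\[
\omega\cdot\xi+\omega\cdot\Phi(\xi)=\frac{1-r^{2}}{1+r^{2}}+\frac{1-r'^{2}}{1+r'^{2}}=\frac{2(1-r_{0}^{4})}{(1+r^{2})(1+r'^{2})}>0 .
\]
Integrating against $e^{n\varphi}\dd\xi$ contradicts \eqref{bal}.

So $D>0$ or $h_{\lambda_{0}}\not\equiv0$. By \eqref{weak} and Lemma \ref{key}(iii), $[h_{\lambda_{0}},\psi]>0$ for every nonzero $\psi\in\cC_{\lambda_{0}}$. This means that
\begin{equation}\label{strict}
f_{\lambda_{0}}>0\qquad\text{a.e. in }\Sigma_{\lambda_{0}}.
\end{equation}

By the definition of $\lambda_{0}$, there are positive numbers $\lambda_{k}\to\lambda_{0}$ with $h_{\lambda_{k}}\notin\cC_{\lambda_{k}}$. Splitting $f_{\lambda_{k}}$ into its positive and negative parts on $\Sigma_{\lambda_{k}}$, we write
\[
h_{\lambda_{k}}=h_{k}^{+}-h_{k}^{-},\qquad h_{k}^{\pm}\in\cC_{\lambda_{k}},\qquad[h_{k}^{+},h_{k}^{-}]=0,\qquad h_{k}^{-}\neq0 .
\]
Taking $\psi=h_{k}^{-}$ in \eqref{weak} and using Lemma \ref{key}(iii), we obtain
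\[
-[h_{k}^{-}]^{2}\geq B_{\lambda_{k}}(h_{k}^{+},h_{k}^{-})-B_{\lambda_{k}}(h_{k}^{-},h_{k}^{-})\geq-B_{\lambda_{k}}(h_{k}^{-},h_{k}^{-}).
\]
Let $\psi_{k}:=h_{k}^{-}/[h_{k}^{-}]$. By Lemma \ref{key}(ii),
\begin{equation}\label{lower}
1\leq C\|\hat\psi_{k}\|_{H^{s}(\Sn)}^{2}.
\end{equation}

By \eqref{strict} and the continuity of $f_{\lambda}$, for a.e.\ $x$ we have $(-\Delta)^{\sigma/2}\psi_{k}(x)=0$ for all large $k$. Hence $(-\Delta)^{\sigma/2}\psi_{k}\rightharpoonup0$ in $L^{2}(\R^{n})$. By \eqref{equiv}, a subsequence of $\hat\psi_{k}$ converges weakly in $H^{\sigma}(\Sn)$. Its limit is $\hat\psi$ for some $\psi\in X_{\lambda_{0}}$ with $[\psi]=0$, so the limit is zero. The embedding $H^{\sigma}(\Sn)\subset H^{s}(\Sn)$ is compact, and this contradicts \eqref{lower}. Thus $\lambda_{0}=0$.

Applying this to $e$ and to $-e$, we find $f_{0}\equiv0$, and hence $h_{0}\equiv0$. Since $\zeta$ and $e$ are arbitrary, $\varphi$ is invariant under the reflection in every great sphere. It is therefore constant.
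\end{proof}

Equation \eqref{PDE} is \eqref{eqD} with $\sigma=\frac n2$, with $D=(1-t)(n-1)!$, and with $\kappa\beta$ in place of $\kappa$. So Proposition \ref{class} proves Theorem \ref{thm0}(i).

\medskip

We turn to the inequality. For $0<\tau<\frac n2$ we use the M\"obius invariant norms
\[
\|f\|_{\tau}^{2}:=\frac{1}{P_{\tau}(1)}\int_{\Sn}fP_{\tau}f\dd\xi,\qquad\|\omega\|_{-\tau}^{2}:=P_{\tau}(1)\int_{\Sn}\omega P_{\tau}^{-1}\omega\dd\xi .
\]
They are dual to each other for the pairing $\langle\omega,f\rangle=\int\omega f\dd\xi$. In order to build the sign condition into the variational problem, we define, for $0\leq w\in H^{s}(\Sn)$,
\[
\cN(w):=\max\big\{\langle\omega,w\rangle:\ \omega\in H^{-s}(\Sn),\ \omega\geq0,\ \|\omega\|_{-s}\leq1\big\}.
\]
The maximum is attained by weak compactness. By mollification with the heat kernel, it is also the supremum over smooth $\omega\geq0$. The functional $\cN$ is monotone, sublinear and M\"obius invariant, and it satisfies $\cN(w)\leq\|w\|_{s}$ and $\cN(1)=1$. By the Cauchy--Schwarz inequality and its case of equality,
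\begin{equation}\label{CS}
\begin{gathered}
\text{if }P_{s}w\geq0\text{ and }w\neq0,\text{ then }\cN(w)=\|w\|_{s},\\
\text{and the optimal $\omega$ is a positive multiple of }P_{s}w.
\end{gathered}
\end{equation}

We also need a standard chain rule estimate. For $0<\tau<1$ let
\[
D_{\tau}f(\xi):=\left(\int_{\Sn}\frac{|f(\xi)-f(\eta)|^{2}}{|\xi-\eta|^{n+2\tau}}\dd\eta\right)^{\frac12},
\]
and let $D_{1}f:=|\nabla f|$. Stein's theorem \cite{St} and the Sobolev embedding give
\[
\|D_{\tau}f\|_{L^{r}}\leq C\|f\|_{H^{\sigma}},\qquad\frac1r=\frac12-\frac{\sigma-\tau}{n},\quad\tau<\sigma .
\]
For convex $\Psi$ we have $|\Psi(a)-\Psi(b)|\leq\max\{|\Psi'(a)|,|\Psi'(b)|\}\,|a-b|$. H\"older's inequality therefore yields
\begin{equation}\label{chain}
\|D_{\tau}\Psi(f)\|_{L^{2}}\leq C\|\Psi'(f)\|_{L^{n/(\sigma-\tau)}}\|f-\bar f\|_{H^{\sigma}},
\end{equation}
where $\bar f$ is the mean of $f$.

From now on $\sigma=\frac n2$. For $\varphi\in H^{n/2}(\Sn)$ and $0<t\leq1$ we put
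\begin{equation}\label{Jt}
J_{t}(\varphi):=\frac1\beta\ln\cN(e^{\beta\varphi})-\int_{\Sn}\varphi\dd\xi-\frac{1}{2t(n-1)!}\int_{\Sn}\varphi P_{\frac n2}\varphi\dd\xi .
\end{equation}
This functional is unchanged when a constant is added to $\varphi$, and $J_{t}(0)=0$.

\begin{lem}\label{exist0}
For $0<t<1$, the functional $J_{t}$ attains its maximum. The same is true of the functional $\tilde J_{t}$ obtained by replacing $\cN(e^{\beta\varphi})$ with $\|e^{\beta\varphi}\|_{s}$ in \eqref{Jt}.
\end{lem}
\begin{proof}
Assume that $\bar\varphi=0$. By \eqref{chain},
\[
\|e^{\beta\varphi}\|_{s}\leq C\|e^{\varphi}\|_{L^{n}}^{\beta}\big(1+\|\varphi\|_{H^{n/2}}\big).
\]
Combining this with Beckner's inequality, which is \eqref{Beckner} for $\tau=\frac n2$, we get
\[
J_{t}(\varphi)\leq\tilde J_{t}(\varphi)\leq C+C\ln\big(1+\|\varphi\|_{H^{n/2}}\big)-c\Big(\frac1t-1\Big)\|\varphi\|_{H^{n/2}}^{2}.
\]
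So a maximizing sequence is bounded, and we may assume that $\varphi_{k}\rightharpoonup\varphi$. Then $e^{\beta\varphi_{k}}\to e^{\beta\varphi}$ in $L^{r}$ for every $r<\infty$.

The convergence also holds in $H^{s}$. If $s<1$, this is because \eqref{chain} bounds the sequence in $H^{\tau}$ for some $\tau>s$. If $s=1$, then $n\geq4$ and $\nabla\varphi_{k}\to\nabla\varphi$ in $L^{3}$, which suffices. Both functionals are therefore upper semicontinuous along the sequence.
\end{proof}

\begin{lem}\label{EL0}
Let $0<t\leq1$. Every maximizer $\varphi$ of $J_{t}$ is smooth, satisfies $Q_{s}\geq0$, and solves \eqref{PDE} for some $\kappa>0$.
\end{lem}
\begin{proof}
Let $w:=e^{\beta\varphi}$, and let $\omega$ be optimal for $\cN(w)$. For smooth $\psi$ we have $\cN(we^{\epsilon\beta\psi})\geq\langle\omega,we^{\epsilon\beta\psi}\rangle$, with equality at $\epsilon=0$. Differentiating at $\epsilon=0$, we find
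\begin{equation}\label{ELa}
P_{\frac n2}\varphi+t(n-1)!=t(n-1)!\,\frac{w\omega}{\langle\omega,w\rangle}\geq0
\end{equation}
in the sense of distributions.

Let $\varphi_{j}$ be mollifications of $\varphi$ by the heat kernel, and let $w_{j}:=e^{\beta\varphi_{j}}$. Then $P_{n/2}\varphi_{j}+(n-1)!\geq0$. Lemma \ref{pos} and \eqref{convex} give
\[
0<P_{s}w_{j}\leq w_{j}\big(P_{s}(1)+\beta L_{s}\varphi_{j}\big).
\]
Since $2s\leq\frac n2$, we have $L_{s}\varphi_{j}\to L_{s}\varphi$ in $L^{2}$. Also $w_{j}\to w$ in every $L^{r}$, $r<\infty$. Hence $P_{s}w\geq0$, and $P_{s}w\in L^{r}$ for all $r<2$. By \eqref{CS}, $\omega$ is a positive multiple of $P_{s}w$. Thus \eqref{ELa} is \eqref{PDE}, with right side in $L^{3/2}$.

It follows that $\varphi$ lies in the Bessel potential space $H^{n,3/2}$. For $a\geq n$, the space $H^{a,3/2}$ is stable under composition with smooth functions, and its elements multiply $H^{b,3/2}$ into itself for $0\leq b\leq a$ (see \cite{RS}). So $\varphi\in H^{a,3/2}$ implies $wP_{s}w\in H^{a-2s,3/2}$, and then $\varphi\in H^{a+n-2s,3/2}$. By iteration, $\varphi$ is smooth.
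\end{proof}

Let $0<t<1$. By Lemmas \ref{exist0} and \ref{EL0} and Theorem \ref{thm0}(i), the maximizers of $J_{t}$ are constants. Hence $J_{t}\leq0$. Letting $t\to1$, we conclude that
\begin{equation}\label{Jneg}
J_{t}\leq0\quad\text{on }H^{\frac n2}(\Sn),\qquad0<t\leq1 .
\end{equation}
If $Q_{s}\geq0$, then by \eqref{CS} the inequality $J_{1}(\varphi)\leq0$ is exactly \eqref{ineq0}. If equality holds, then $\varphi$ maximizes $J_{1}$, and $g$ is round by Lemma \ref{EL0} and part (i). Round metrics give equality by M\"obius invariance. This completes the proof of Theorem \ref{thm0}.

\section{Proof of Theorem \ref{thm1}}

In this section $\gamma>0$, $\theta=\beta/\gamma$ and $p:=n/\gamma$. By \eqref{cov}, we identify $u\in H^{\sigma}(\Sn)$ with $\rho^{\gamma}u\in\dot H^{\sigma}(\R^{n})$. Since $(\theta-1)/p=(\sigma-s)/n$, estimate \eqref{chain} gives
\begin{equation}\label{chain1}
\cN(|u|^{\theta})\leq\big\||u|^{\theta}\big\|_{s}\leq C\|u\|_{L^{p}}^{\theta-1}\|u\|_{\sigma}.
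\end{equation}

We first prove a regularity lemma.

\begin{lem}\label{reg}
Let $0\neq u\in H^{\sigma}(\Sn)$ satisfy $P_{\sigma}u\geq0$. Then $u\geq c>0$. Moreover, with $w:=u^{\theta}$ and $V:=u^{\theta-1}$, we have
\begin{equation}\label{sand}
0\leq P_{s}w\leq\theta\,VP_{s}u\in L^{\frac{2n}{n+2s}}(\Sn).
\end{equation}
If in addition $P_{\sigma}u=\kappa VP_{s}w$ for some $\kappa>0$, then $u$ is smooth and $u^{2/\gamma}g_{0}$ is round.
\end{lem}
\begin{proof}
The lower bound holds because the kernel of $P_{\sigma}^{-1}$ is bounded below by a positive constant. Let $u_{j}$ be mollifications of $u$ by the heat kernel. By Lemma \ref{pos} and \eqref{convex},
\[
0<P_{s}(u_{j}^{\theta})\leq\theta u_{j}^{\theta-1}P_{s}u_{j}.
\]
We have $u_{j}^{\theta-1}\to V$ in $L^{n/(\sigma-s)}$. Since $\sigma\geq2s$, we also have $P_{s}u_{j}\to z:=P_{s}u$ in $L^{r_{0}}$, where $\frac{1}{r_{0}}=\frac12-\frac{\sigma-2s}{n}$. Passing to the limit gives \eqref{sand}.

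Now assume the equation, and put $\delta:=2(\sigma-s)/n$. By \eqref{sand}, we can write $P_{\sigma}u=Kz$ with $0\leq K\leq CV^{2}\in L^{1/\delta}$. Thus
\[
z=T(Kz),\qquad T:=P_{s}P_{\sigma}^{-1}.
\]
The operator $T$ has order $-2(\sigma-s)$. It maps $L^{r}$ to $L^{r^{*}}$, where $\frac{1}{r^{*}}=\frac1r-\delta$, for $1<r<\frac1\delta$.

We apply the usual lifting argument (see \cite{CL2}). Note that $\frac{1}{r_{0}}+\delta=\frac12+\frac\sigma n<1$. Let $r_{0}<r_{1}<\infty$ satisfy $\frac{1}{r_{1}}\geq\frac{1}{r_{0}}-\delta$. Write $K=K_{1}+K_{2}$, where $K_{2}$ is bounded and $\|K_{1}\|_{L^{1/\delta}}$ is so small that $f\mapsto T(K_{1}f)$ is a contraction on both $L^{r_{0}}$ and $L^{r_{1}}$. Since $T(K_{2}z)\in L^{r_{1}}$, we get $z\in L^{r_{1}}$.

By iteration, $z\in L^{r}$ for all $r<\infty$. Hence $u$ is bounded, and then $u\in H^{2\sigma,r}$ for all $r<\infty$. Since $u\geq c$, the bootstrap in the proof of Lemma \ref{EL0} applies and gains $2(\sigma-s)$ derivatives at each step. So $u$ is smooth. The metric $u^{2/\gamma}g_{0}$ has $Q_{s}\geq0$, and its $Q_{\sigma}$ is a positive constant multiple of $Q_{s}$. By Proposition \ref{class}, it is round.
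\end{proof}

We can now prove Theorem \ref{thm1}(i). Transplant the solution to $\Sn$. Then $u\in H^{\sigma}(\Sn)$, $u^{\theta}\in H^{s}(\Sn)$, and
\[
P_{\sigma}u=\kappa VP_{s}w\geq0\qquad\text{on }\Sn\setminus\{\zeta\}.
\]
Since $\sigma<\frac n2$, there are cutoff functions $0\leq\chi_{j}\leq1$, vanishing near $\zeta$, such that $\chi_{j}\psi\to\psi$ in $H^{\sigma}$ for every smooth $\psi$. Hence $P_{\sigma}u\geq0$ on all of $\Sn$. By \eqref{sand}, $VP_{s}w\in L^{2n/(n+2\sigma)}\subset H^{-\sigma}$, so the equation also holds on all of $\Sn$. Lemma \ref{reg} gives \eqref{bubble}. The value of $c$ is found by inserting a constant function in the equation on $\Sn$.

\medskip

For part (ii), we study
\[
S:=\sup\big\{\cN(|u|^{\theta}):\ u\in H^{\sigma}(\Sn),\ \|u\|_{\sigma}=1\big\}.
\]
By \eqref{chain1}, $1\leq S<\infty$. The map $u\mapsto\cN(|u|^{\theta})^{1/\theta}$ is a supremum of weighted $L^{\theta}$ norms, so it is a continuous norm on $H^{\sigma}(\Sn)$.

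We use the following result of G\'erard \cite{Ge}. Suppose that a bounded sequence in $\dot H^{\sigma}(\R^{n})$ does not tend to zero in $L^{p}$. Then, after suitable translations and norm preserving dilations, it has a subsequence with a nonzero weak limit.

\begin{lem}\label{exist1}
The supremum $S$ is attained.
\end{lem}
\begin{proof}
Let $u_{k}$ be a maximizing sequence of smooth functions. By \eqref{chain1}, G\'erard's result and M\"obius invariance, we may assume that $u_{k}\rightharpoonup u$ with $a:=\|u\|_{\sigma}>0$. (If the transformations affect smoothness at the pole, we approximate again.) Choose smooth $\tilde u_{k}\to u$ in $H^{\sigma}$, and put $r_{k}:=u_{k}-\tilde u_{k}$. Then $\|r_{k}\|_{\sigma}^{2}\to1-a^{2}$. By compactness $r_{k}\to0$ in $H^{s}$, and so $|r_{k}|\to0$ in $H^{s}$, because $s\leq1$.

Fix a smooth function $y$. Choose smooth $\omega_{k}\geq0$ with $\|\omega_{k}\|_{-s}=1$ and
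\[
\langle\omega_{k},|y+r_{k}|^{\theta}\rangle\geq\cN(|y+r_{k}|^{\theta})-\frac1k .
\]
Along a subsequence, $\omega_{k}\rightharpoonup\omega$; put $b:=\|\omega\|_{-s}\leq1$. Note that $\langle\omega_{k},|r_{k}|\rangle\to0$.

Let $\omega_{k}':=\omega_{k}\mathbf{1}_{\{|r_{k}|>1\}}$ and $\omega_{k}'':=\omega_{k}-\omega_{k}'$. The kernel of $P_{s}^{-1}$ is positive, so
\[
\|\omega_{k}'\|_{-s}^{2}+\|\omega_{k}''\|_{-s}^{2}\leq1 .
\]
The mass of $\omega_{k}'$ tends to zero, and hence $\omega_{k}''\rightharpoonup\omega$. It follows that $\limsup\|\omega_{k}'\|_{-s}^{2}\leq1-b^{2}$.

Since $y$ is bounded, for every $\epsilon>0$ we have
\[
|y+r_{k}|^{\theta}\leq|y|^{\theta}+(1+\epsilon)|r_{k}|^{\theta}\mathbf{1}_{\{|r_{k}|>1\}}+C_{\epsilon,y}|r_{k}| .
\]
Integrate against $\omega_{k}$, let $k\to\infty$, and then let $\epsilon\to0$. Along the subsequence we obtain
\begin{align*}
\limsup_{k\to\infty}\cN(|y+r_{k}|^{\theta})&\leq S\Big(b\,\|y\|_{\sigma}^{\theta}+(1-b^{2})^{\frac12}(1-a^{2})^{\frac\theta2}\Big)\\
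&\leq S\big(\|y\|_{\sigma}^{2\theta}+(1-a^{2})^{\theta}\big)^{\frac12}.
\end{align*}
On the other hand,
\[
\liminf_{k\to\infty}\cN(|y+r_{k}|^{\theta})^{1/\theta}\geq S^{1/\theta}\big(1-\|y-u\|_{\sigma}\big).
\]
Letting $y\to u$, we find $1\leq a^{2\theta}+(1-a^{2})^{\theta}$. Since $\theta>1$ and $a>0$, this forces $a=1$. So $u_{k}\to u$ strongly, and $u$ is a maximizer.
\end{proof}

\begin{lem}\label{EL1}
If $u\geq c>0$ is a maximizer for $S$, then $u$ is smooth and $u^{2/\gamma}g_{0}$ is round.
\end{lem}
\begin{proof}
Let $w=u^{\theta}$ and $V=u^{\theta-1}$, and let $\omega$ be optimal for $\cN(w)$. Since $u\geq c$, the function $V$ is a Lipschitz function of $w$, and so $V\in H^{s}$. For smooth $\psi$, convexity gives
\[
S+\epsilon\theta\langle\omega,V\psi\rangle\leq\langle\omega,|u+\epsilon\psi|^{\theta}\rangle\leq S\|u+\epsilon\psi\|_{\sigma}^{\theta}.
\]
Both ends are equal to $S$ at $\epsilon=0$. Differentiating, we find that $P_{\sigma}u$ is a positive multiple of $V\omega$. In particular $P_{\sigma}u\geq0$. By \eqref{sand}, $P_{s}w\geq0$, so by \eqref{CS}, $\omega$ is a positive multiple of $P_{s}w$. The conclusion now follows from Lemma \ref{reg}.
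\end{proof}

In the chart $\zeta$, define
\begin{equation}\label{Tz}
T_{\zeta}u:=G_{\frac\sigma2}\big|(-\Delta)^{\frac\sigma2}u\big| .
\end{equation}
Then $\|T_{\zeta}u\|_{\sigma}=\|u\|_{\sigma}$ and $T_{\zeta}u\geq|u|$. If $u\neq0$, then $T_{\zeta}u$ is bounded away from zero on compact subsets of $\Sn\setminus\{\zeta\}$.

Let $u$ be a maximizer and let $\zeta'\neq\zeta$. Since $\cN$ is monotone, $T_{\zeta'}T_{\zeta}u$ is also a maximizer, and it is bounded below by a positive constant on $\Sn$. By Lemma \ref{EL1} and M\"obius invariance,
\begin{equation}\label{S1}
S=1 .
\end{equation}
If $g=u^{2/\gamma}g_{0}$ is smooth and $Q_{s}\geq0$, then \eqref{CS} and \eqref{S1} give
\[
\cE_{s}(g)^{\beta}=\|u^{\theta}\|_{s}=\cN(u^{\theta})\leq\|u\|_{\sigma}^{\theta}=\cE_{\sigma}(g)^{\beta}.
\]
If equality holds, then $g$ is round by Lemma \ref{EL1}. The converse follows from M\"obius invariance. This completes the proof of Theorem \ref{thm1}.

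\section{Proof of Theorem \ref{thm2}}

In this section $s=1$ and $2\leq\sigma\leq\frac n2$. We show that the maximizers of the unconstrained problems have nonnegative scalar curvature, so that the results above apply to them.

The link is the identity $\nu=V(-\Delta U)-F''(U)|\nabla U|^{2}$. If $-\Delta U\geq0$ in the chart $\zeta$, it gives
\[
Q_{1}\geq-(\beta-\gamma)\,e^{-2\varphi}\big|\nabla\big(\varphi+\ln|\cdot-\zeta|^{2}\big)\big|^{2}\qquad\text{a.e. on }\Sn .
\]
Letting $\zeta$ run through a countable dense set and using \eqref{pole}, we conclude that
\begin{equation}\label{allcharts}
\text{if }-\Delta U\geq0\text{ in every chart, then }Q_{1}\geq0\text{ a.e.}
\end{equation}
This only requires that $U$ have weak second derivatives and that the chain rule hold.

\medskip
\emph{Case (i): $\sigma<\frac n2$.} Inequality \eqref{ineq1} says that $\||u|^{\theta}\|_{1}\leq\|u\|_{\sigma}^{\theta}$. In any chart, with $q:=2\theta-1$,
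\begin{equation}\label{Idef}
I(u):=\big\||u|^{\theta}\big\|_{1}^{2}=c\int_{\R^{n}}|u|^{q-1}|\nabla u|^{2}\dd x=\frac cq\int_{\R^{n}}|u|^{q-1}u\,(-\Delta u)\dd x .
\end{equation}
The last equality extends from $C_{c}^{\infty}$ to $\dot H^{\sigma}$ by the H\"older and Sobolev inequalities. Let
\[
\tilde S:=\sup\{I(u):\ \|u\|_{\sigma}=1\}\geq1 .
\]

By \eqref{chain1} and G\'erard's result, there is a maximizing sequence with $u_{k}\rightharpoonup u\neq0$. We may assume that $u_{k}\to u$ and $\nabla u_{k}\to\nabla u$ a.e. The sequences $u_{k}$ and $\nabla u_{k}$ are bounded in $L^{p}$ and $L^{r}$ respectively, where $\frac{q-1}{p}+\frac2r=1$. The function $j(y,Y):=|y|^{q-1}|Y|^{2}$ is continuous, and it is homogeneous of degree one under $(y,Y)\mapsto(\tau^{1/p}y,\tau^{1/r}Y)$. Hence, for every $\epsilon>0$,
\[
|j(y+y',Y+Y')-j(y,Y)|\leq\epsilon\big(|y|^{p}+|Y|^{r}\big)+C_{\epsilon}\big(|y'|^{p}+|Y'|^{r}\big).
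\]
The argument of Brezis and Lieb \cite{BL} now gives $I(u_{k})=I(u)+I(u_{k}-u)+o(1)$. With $a:=\|u\|_{\sigma}$, we get $1\leq a^{2\theta}+(1-a^{2})^{\theta}$, and so $a=1$. Thus $\tilde S$ is attained.

Let $u$ be any maximizer. Fix a chart $\zeta$ and put $f:=(-\Delta)^{\sigma/2}u$. With $T_{\zeta}$ as in \eqref{Tz}, the condition $\sigma\geq2$ gives
\[
|\Delta u|=|G_{\frac\sigma2-1}f|\leq G_{\frac\sigma2-1}|f|=-\Delta T_{\zeta}u .
\]
If $f$ changed sign, then $|u|<T_{\zeta}u$ a.e., and \eqref{Idef} would give $I(u)<I(T_{\zeta}u)$. This is impossible. So $f$ has one sign in each chart, and this is the sign of $u$.

Replacing $u$ by $-u$ if necessary, we have $f\geq0$ in every chart. Therefore $u\geq c>0$ on $\Sn$, and $-\Delta U\geq0$ in every chart. On $\Sn$, the functions $u^{\theta-1}\Delta u$ and $u^{\theta-2}|\nabla u|^{2}\leq Cu^{q-1}|\nabla u|^{2}$ are integrable. So the chain rule holds and $P_{1}(u^{\theta})\in L^{1}$. By \eqref{allcharts}, $P_{1}(u^{\theta})\geq0$. Now \eqref{CS} and \eqref{S1} give
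\[
\tilde S=\cN(u^{\theta})^{2}\leq1 .
\]
This proves \eqref{ineq1}. It also shows that $u$ is a maximizer for $S$, so $u$ has the form \eqref{bubble} by Lemma \ref{EL1}. The functions \eqref{bubble} give equality by M\"obius invariance.

\medskip
\emph{Case (ii): $\sigma=\frac n2$.} Here $\beta=\frac{n-2}{2}$ and $P_{1}=-\Delta+\beta(\beta+1)$. So \eqref{ineq2} says that $\tilde J_{1}\leq0$, where $\tilde J_{t}$ is the functional of Lemma \ref{exist0}. We claim that, for $0<t\leq1$, every maximizer $\varphi$ of $\tilde J_{t}$ is smooth, solves \eqref{PDE} for some $\kappa>0$, and has $Q_{1}\geq0$.

The Euler--Lagrange equation of $\tilde J_{t}$ is \eqref{PDE}. Its right side is
\[
\kappa e^{2\beta\varphi}\big(P_{1}(1)-\beta\Delta\varphi-\beta^{2}|\nabla\varphi|^{2}\big).
\]
This lies in $L^{3/2}$, because $\Delta\varphi$ and $|\nabla\varphi|^{2}$ belong to $L^{n/2}$ and $n\geq4$. As in Lemma \ref{EL0}, $\varphi$ is smooth.

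Fix a chart, and let $f:=(-\Delta)^{n/4}U=G_{n/4}\mu$. We have $\mu=O(|x|^{-2n})$ and $\int\mu\dd x=(n-1)!\,|\Sn|>0$. Hence $|x|^{n/2}f(x)$ has a positive limit at infinity, and $f^{-}:=\max\{-f,0\}$ is bounded with compact support. Suppose that $f^{-}\not\equiv0$, and put
\[
\psi:=G_{\frac n4}(2f^{-})>0 .
\]
Then $\psi\in H^{n/2}(\Sn)$. We compare the terms in
\[
\tilde J_{t}(\varphi)=\frac1\beta\ln\|e^{\beta\varphi}\|_{1}-\frac{E(\varphi)}{t(n-1)!}+\Big(\frac1t-1\Big)\int_{\Sn}\varphi\dd\xi
\]
at $\varphi$ and at $\varphi+\psi$, where
\[
E(\varphi):=\int_{\Sn}\Big(\frac12\varphi P_{\frac n2}\varphi+(n-1)!\,\varphi\Big)\dd\xi .
\]
The last term does not decrease, since $\psi>0$. The term $E$ is unchanged, because by \eqref{cov} and Fubini's theorem
\begin{align*}
|\Sn|\big(E(\varphi+\psi)-E(\varphi)\big)&=\int_{\R^{n}}\psi\mu\dd x+\frac12\int_{\R^{n}}(2f^{-})^{2}\dd x\\
&=\int_{\R^{n}}2f^{-}(f+f^{-})\dd x=0 .
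\end{align*}
Finally, integration by parts gives
\[
\|e^{\beta\varphi}\|_{1}^{2}=c\int_{\R^{n}}e^{2\beta U}(-\Delta U)\dd x,
\]
and likewise for $\varphi+\psi$; the boundary terms on $\partial B_{R}$ are $O(R^{2-n})$. Since
\[
-\Delta(U+\psi)=G_{\frac n4-1}|f|\geq|\Delta U|\qquad\text{and}\qquad\psi>0,
\]
the first term increases strictly. This contradicts the maximality of $\varphi$. Hence $f\geq0$, and so $-\Delta U=G_{\frac n4-1}f\geq0$ in every chart. By \eqref{allcharts}, $Q_{1}\geq0$, and the claim is proved.

For $t<1$, a maximizer $\varphi$ of $\tilde J_{t}$ exists by Lemma \ref{exist0}. By the claim, \eqref{CS} and \eqref{Jneg}, we have $\tilde J_{t}(\varphi)=J_{t}(\varphi)\leq0$. So $\tilde J_{t}\leq0$, and letting $t\to1$ gives \eqref{ineq2}.

If equality holds in \eqref{ineq2}, then $\varphi$ maximizes $\tilde J_{1}$. By the claim and Theorem \ref{thm0}(i), the metric $e^{2\varphi}g_{0}$ is round. The converse follows from M\"obius invariance. This completes the proof of Theorem \ref{thm2}.

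\end{document}
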